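\documentclass[12pt, a4paper]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pdet}{\operatorname{det}^{+}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}

\begin{document}

\title[Compact asymptotically harmonic manifolds]{Compact asymptotically
harmonic manifolds of exponential growth are locally symmetric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A manifold without conjugate points is asymptotically harmonic if all its
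horospheres have the same constant mean curvature $h$. A.~Zimmer conjectured
that a compact manifold of this kind is flat or locally symmetric of rank one.
This was known under additional hypotheses, such as rank one, no focal points,
or a Gromov hyperbolic fundamental group.

We prove the conjecture for $h>0$, in all dimensions and with no further
hypothesis. In the first part we show that the horospherical foliations are
minimal and real analytic, without assuming any hyperbolicity. In the second
part we show that the rank is constant, and then that it is one. Hence the
geodesic flow is Anosov and the known rigidity theorems apply.

It follows that the conjecture holds for every compact manifold whose
fundamental group is not of intermediate growth.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

A complete Riemannian manifold without conjugate points is called
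asymptotically harmonic if there is a constant $h$ such that every Busemann
function $b$ on its universal cover is $C^2$ and satisfies $\Delta b=h$. Flat
manifolds and locally symmetric spaces of negative curvature are examples. The
notion was introduced in 1990 by F.~Ledrappier \cite{Led} in his study of
harmonic and Bowen--Margulis measures. By 1995 the work of P.~Foulon and
F.~Labourie \cite{FL}, of Y.~Benoist, P.~Foulon and F.~Labourie \cite{BFL} and
of G.~Besson, G.~Courtois and S.~Gallot \cite{BCG} had shown that compact
examples of negative curvature are locally symmetric. For dimension three see
\cite{HKS,SS}, and for homogeneous Einstein manifolds see \cite{He}.

In his work on the smaller class of harmonic manifolds, G.~Knieper \cite{Kn}
observed that an Anosov geodesic flow can replace negative curvature. He
defined the rank of a geodesic by the kernel of the difference $D$ of the
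second fundamental forms of its two horospheres. His key idea is that
harmonicity controls the determinant of $D$, and with it the small eigenvalues.
In rank one this gives the Anosov property. For manifolds without focal points
it gives constant rank and partial hyperbolicity, and higher rank is then
excluded with the help of flats.

In 2012 A.~Zimmer \cite{Zi} conjectured that every compact asymptotically
harmonic manifold is flat or locally symmetric of rank one. He proved this if
some geodesic has rank one, if there are no focal points, if the universal
cover is Gromov hyperbolic, or if its volume growth is purely exponential.
G.~Knieper and N.~Peyerimhoff \cite{KP1,KP2} developed the rank one theory
without a compact quotient. Recently, with J.H.~Park \cite{KPP}, they weakened
the hypothesis on the mean curvature, again in rank one. To our knowledge
higher rank has not been excluded in general. Without convexity there is no
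flat strip theorem and no rank rigidity theorem to appeal to.

We show that none of these hypotheses is needed: \emph{every compact
asymptotically harmonic manifold with $h>0$ is locally symmetric of negative
curvature} (theorem~\ref{main}). The condition $h>0$ means that the fundamental
group grows exponentially. For polynomial growth the manifold is flat by a
theorem of N.~Lebedeva \cite{Leb}. The one case of the conjecture which we do
not prove is therefore that of a fundamental group of intermediate growth,
where $h=0$. Flatness for $h=0$ is asserted in a preprint of H.~Shah
\cite{Sh}. We have not verified that argument and do not use it.

We follow Knieper's plan of passing from the determinant to constant rank, to
partial hyperbolicity and finally to rank one. Since we have neither a radial
volume density nor flats, the first and last steps need new proofs. We replace
$\det D$ by the flow invariant tensor formed from the largest nonvanishing
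minors of $D$. We replace the flats by two integral formulas, obtained by
differentiating across the horospherical foliation. This requires smoothness of
the foliation before any hyperbolicity is known.

In section~\ref{s2} we show that the fundamental group acts minimally on the
space of Busemann functions. In section~\ref{s3} we prove that the metric and
this action are real analytic. In section~\ref{s4} we compute the
Radon--Nikodym derivatives of the visibility measures and deduce that the
foliation is analytic. In section~\ref{s5} we show that the rank is constant,
and in section~\ref{s6} that it is one. The appendix contains two facts on
analytic functions.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Busemann functions and volume growth}\label{s2}

Throughout, $M=X/\Gamma$ is a closed connected smooth asymptotically harmonic
manifold of dimension $n\ge2$ with universal cover $X$, and $o\in X$ is a base
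point. We write $\phi^t$ for the geodesic flow, $\mu_L$ for the Liouville
measure, $dx$ for the volume of $X$, and $c_v$ for the geodesic with
$\dot c_v(0)=v\in SX$. The Busemann function
$b_v=\lim_{t\to\infty}(d(\cdot,c_v(t))-t)$ has unit gradient, equal to $-v$ at
$c_v(0)$. It is smooth since $\Delta b_v=h$.

\begin{dfn}
The boundary $\partial X$ is the set of smooth functions $b$ on $X$ with
$|\nabla b|=1$, $\Delta b=h$ and $b(o)=0$, with the $C^\infty_{\rm loc}$
topology. We write $b_\xi$ for the function corresponding to
$\xi\in\partial X$.
\end{dfn}

By elliptic estimates $\partial X$ is compact. The group $\Gamma$ acts by
$b_{\gamma\xi}=b_\xi\circ\gamma^{-1}-b_\xi(\gamma^{-1}o)$. The next lemma is
known, see \cite{RSh,Zi}.

\begin{lemma}\label{homeo}
The map $\Phi:X\times\partial X\to SX$, $\Phi(x,\xi)=\nabla b_\xi(x)$, is an
equivariant homeomorphism.
\end{lemma}

\begin{proof}
It is continuous and proper, and the functions $b_{-v}$ show that it is onto.
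If $\nabla b_\xi(x)=v$, then $b_\xi(c_{-v}(t))=b_\xi(x)-t$. Hence
$b_\xi-b_\xi(x)\le b_{-v}$, with equality at $x$. The difference is harmonic
and so vanishes. Thus $\Phi$ is injective.
\end{proof}

We call the sets $\Phi(X\times\{\xi\})$, and their images in $SM$,
\emph{leaves}, and identify a leaf in $SX$ with $X$. On a leaf, $\phi^t$ is the
gradient flow of $b=b_\xi$, and it preserves $e^{-hb}dx$. The operators
$\nabla$, $\dv$ and $\Delta$ always act along the leaves.

For $v=\Phi(x,\xi)$ define symmetric endomorphisms of $v^\perp$ by
$$
U(v)=\nabla^2b_\xi(x)|_{v^\perp},\qquad S(v)=-U(-v),\qquad D(v)=U(v)-S(v).
$$
They are continuous in $v$, and $\tr U=h=-\tr S$. Both $U$ and $S$ solve the
Riccati equation along the flow. From $b_v+b_{-v}\ge0$ we get $D\ge0$, and so
$h\ge0$. Let $U_v(t),S_v(t):v^\perp\to(\phi^tv)^\perp$ be the Jacobi tensors
with initial value $\id$ and initial derivatives $U(v)$ and $S(v)$. Then
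$U_v(t)$ is the differential of the gradient flow along a horosphere, and
$\det U_v(t)=e^{ht}$.

Let $G_t(v)$ be the Hessian of $r=d(c_v(-t),\cdot)$ at $c_v(0)$, restricted to
$v^\perp$. As $t\to\infty$ it decreases to the unstable Green solution $G(v)$
of the Riccati equation. Since $r-b_\xi$ has a minimum at $c_v(0)$, we have
$U\le G\le G_t$. Hence every distance function $r$ satisfies $\Delta r\ge h$.
If $A_v$ is the Jacobi tensor with $A_v(0)=0$ and $A_v'(0)=\id$, it follows as
in \cite{Kn} that for some $c>0$
\begin{equation}\label{lower}
\det A_v(t)\ge c\,e^{ht}\qquad\text{for all } v\in SX,\ t\ge1 .
\end{equation}

Part (b) of the following lemma is also proved in \cite{Zi}.

\begin{lemma}\label{subexp}
{\rm (a)} For each $\eps>0$ there is $C_\eps$ such that $\|U_v(-t)\|$ and
$\|S_v(t)\|$ are at most $C_\eps e^{\eps t}$ for all $v$ and all $t\ge0$.

{\rm (b)} $G=U$ holds $\mu_L$-almost everywhere.
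\end{lemma}

\begin{proof}
Let $\mu$ be a flow invariant probability measure on $SM$. At $\mu$-almost
every $v$ the contact hyperplane splits as $E^-\oplus E^0\oplus E^+$ according
to the sign of the Lyapunov exponents. By the Pesin unstable manifold theorem
\cite{Ru}, $E^+$ is tangent to a disc of vectors $v'$ for which, after lifting
to $X$, $d(c_v(-t),c_{v'}(-t))\to0$ as $t\to\infty$. Then $b_{-v'}=b_{-v}$, so
the disc lies in the leaf of $v$. Thus the graph of $U(v)$ contains $E^+$.
Being Lagrangian, it lies in the symplectic orthogonal $E^+\oplus E^0$ of
$E^+$. So the exponents of $U_v(t)$ are nonnegative, and the positive exponents
of the flow add up to $h$.

For a continuous subadditive cocycle $a_t$ over a flow on a compact space,
$\lim\frac1t\max a_t$ is the supremum of $\lim\frac1t\int a_t\,d\mu$ over the
ergodic measures $\mu$ \cite{Sc}. With $a_t(v)=\log\|U_v(-t)\|$ and
$S_v(t)=U_{-v}(-t)$ this gives (a). The graph of $G$ is an invariant subbundle,
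and the mean of the sum of its exponents is $\int\tr G\,d\mu$. Hence
$\int\tr G\,d\mu\le h$. Since $G\ge U$, this gives (b).
\end{proof}

\begin{lemma}\label{mean}
Let $r=d(o,\cdot)$, and let $f>0$ be smooth with $\nabla\log f$ bounded. Put
$$
I(t)=\int_{S(o,t)}f,\qquad
\delta(t)=\frac1{I(t)}\int_{S(o,t)}f\,(\Delta r-h).
$$
Then $\delta$ is nonnegative and bounded on $[1,\infty)$, and
$\int_1^t\delta=o(t)$. In particular the volume entropy of $X$ is $h$.
\end{lemma}

\begin{proof}
Since $\Delta r$ is bounded on $\{r\ge1\}$, the function $\delta$ is bounded
and $\log I$ is Lipschitz on $[1,\infty)$.

Fix $x\in X$ and let $y_j\to\infty$. After passing to a subsequence, the
functions $r_j=d(y_j,\cdot)-d(y_j,x)$ converge locally uniformly to a function
$r_\infty$, and the directions from $x$ to $y_j$ converge to some $v$. Then
$r_\infty(c_v(t))=-t$ for $t\ge0$, so $b_v-r_\infty\ge0$, with equality at $x$.
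This function is superharmonic because $\Delta r_j\ge h$. Hence $r_\infty=b_v$.
The nonnegative functions $\Delta r_j-h$ therefore tend to zero as
distributions, and so in $L^1_{\rm loc}$. Since $M$ is compact, it follows that
$$
\int_{B(x,1)}(\Delta r-h)\to0\qquad\text{as } r(x)\to\infty .
$$
Cover $\{t\le r\le t+1\}$ with bounded multiplicity by unit balls centered in
this set. We get $\int_t^{t+1}I\delta\le o(1)\int_{t-1}^{t+2}I$, and hence
$\int_t^{t+1}\delta\to0$. For $f=1$ we have $(\log I)'=h+\delta$, which gives
the last claim.
\end{proof}

\emph{From here up to theorem~\ref{main} we assume $h>0$.}

\begin{prop}\label{minimal}
Every leaf is dense in $SM$. Equivalently, every $\Gamma$-orbit is dense in
$\partial X$.
\end{prop}

\begin{proof}
Let $b=b_\xi$ and $f=e^{-hb/2}$, so that $\Delta f=-\frac{h^2}4f$. For
$J(t)=\int_{B(o,t)}f$ the divergence theorem gives
$J''=(h+\delta)J'-\frac{h^2}4J$. Thus $z=J'/J>0$ satisfies
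$$
z'=-\Big(z-\frac h2\Big)^2+\delta z .
$$
So $z$ is bounded on $[1,\infty)$, and lemma~\ref{mean} gives
$\int_1^t(z-\frac h2)^2=o(t)$. Hence $\log J(t)=\frac h2t+o(t)$, and
$fe^{-(h/2+\eps)r}$ is integrable on $X$ for each $\eps>0$. By \eqref{lower},
$$
\int_{S_oX}\int_1^\infty
\exp\Big(\frac h2\big(t-b(c_v(t))\big)-\eps t\Big)\,dt\,dv<\infty .
$$
The exponent is Lipschitz in $t$, so it is bounded above for almost every $v$.
As $\eps$ and the center $o$ are arbitrary, $b(c_v(t))=t+o(t)$ for almost every
$v\in SX$. For such $v$,
$$
\int_0^t|\dot c_v-\nabla b|^2=2\big(t-b(c_v(t))+b(c_v(0))\big)=o(t).
$$
Hence the distance in $SM$ to the leaf of $\xi$ has time average zero along
almost every orbit. Its integral with respect to $\mu_L$ is then zero, so the
leaf is dense.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The analytic structure of the boundary}\label{s3}

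We do not know in advance that $M$ is Einstein. Nevertheless harmonic
coordinates can be used as in \cite{DK}.

\begin{lemma}\label{ganalytic}
The metric is real analytic in harmonic coordinates.
\end{lemma}

\begin{proof}
At a point $x$, the differentials $db_\xi$ run through all unit covectors.
Choose $b_1,\dots,b_l\in\partial X$, $l=n(n+1)/2$, such that the
$db_a\otimes db_a$ form a basis of the symmetric tensors at $x$. Near $x$ the
linear equations $g^{ij}\partial_ib_a\partial_jb_a=1$ express the $g^{ij}$ as
rational functions of the first derivatives of the $b_a$. In harmonic
coordinates we have
$$
g^{ij}(\partial b_1,\dots,\partial b_l)\,\partial_i\partial_jb_a=h,
\qquad a=1,\dots,l .
$$
This is an analytic elliptic system for $(b_1,\dots,b_l)$. Smooth solutions of
such systems are analytic \cite{Mo}. Hence so are the $g^{ij}$.
\end{proof}

Thus $X$ is an analytic Riemannian manifold, and $\Gamma$ and $\phi^t$ act
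analytically. The idea that the equation $\tr U=h$ forces regularity of $U$ is
due to Foulon and Labourie \cite{FL}, who work with Anosov flows.

\begin{lemma}\label{Uopen}
$U$ is analytic on some nonempty open subset of $SX$.
\end{lemma}

\begin{proof}
Consider the bundle of pairs $(v,W)$, where $v\in SX$ and $W$ is a symmetric
endomorphism of $v^\perp$. Let $Y$ be the Jacobi tensor along $c_v$ with
$Y(0)=\id$ and $Y'(0)=W$. Let $\mathcal Z$ be the common zero set of the
analytic functions $(v,W)\mapsto\det Y(t)-e^{ht}$, $t\in\R$. It contains the
graph of $U$. If $(v,W)\in\mathcal Z$, then $\tr W=h$ and $Y$ is a nonsingular
Lagrange tensor. So $s\mapsto Y(s)\int_{-t}^s(Y^*Y)^{-1}$ is a Jacobi tensor
vanishing at $-t$ (see \cite[section 2]{Kn}), and
$$
G_t(v)-W=\Big(\int_{-t}^0(Y^*Y)^{-1}\Big)^{-1}>0 .
$$
Hence $W\le G(v)$. By lemma~\ref{subexp}(b), the fiber of $\mathcal Z$ over
almost every $v$ consists of $U(v)$ alone.

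Let $P$ be a connected analytic submanifold of least possible dimension that
contains a nonempty open part $P_0$ of the graph of $U$. If a locally defined
analytic function on $P$ vanishes on $P_0$, then so does its differential.
Otherwise its zero set would provide a submanifold of smaller dimension. By
induction all its derivatives vanish on $P_0$. Therefore $P\subset\mathcal Z$.

The image of $P$ in $SX$ has interior points. By Sard's theorem and
analyticity, $P\to SX$ is a submersion on an open dense set. Almost all its
fibers have at most one point, so $\dim P=\dim SX$. By invariance of domain,
$P_0$ is open in $P$. Hence $P_0$ contains a point at which $P\to SX$ is a
local diffeomorphism.
\end{proof}

\begin{prop}\label{boundary}
$\partial X$ carries the structure of an analytic manifold such that $\Gamma$
acts analytically and $b_\xi(x)$ is analytic in $(x,\xi)$. For each $\xi$ there
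is $x\in X$ such that $\Phi$ is a local diffeomorphism at $(x,\xi)$.
\end{prop}

\begin{proof}
Call a topological chart $\tau\mapsto\xi(\tau)$ of $\partial X$, defined on an
open set $O\subset\R^{n-1}$, admissible if $b_{\xi(\tau)}(x)$ is analytic on
$X\times O$ and, for some $x_0$, the map $\tau\mapsto\nabla b_{\xi(\tau)}(x_0)$
is a diffeomorphism onto an open subset of $S_{x_0}X$. The transition map
between two admissible charts is analytic, as one sees by passing through
$S_{x_0}X$. The group $\Gamma$ permutes the admissible charts. By
proposition~\ref{minimal} it suffices to find one.

Let $U$ be analytic near $v_0\in S_{x_0}X$, and extend $U(v)$ by $U(v)v=0$.
Along a geodesic $c$ starting at $x_0$, the field $V=\nabla b_\xi$ solves the
differential equation $V'=U(V)\dot c$. Hence $b_{-v}(x)$ is analytic on
$B\times O$, where $B$ is a small ball about $x_0$ and $O$ is a neighborhood of
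$v_0$ in $S_{x_0}X$. Lemma~\ref{propagate}, applied to the harmonic functions
$b_{-v}-b_{-v_0}$, shows that it is analytic on $X\times O$. This gives an
admissible chart.
\end{proof}

For $w\in T_\xi\partial X$ let $u_w:X\to\R$ be the derivative of $b_\xi$ in the
direction $w$. Differentiating $|\nabla b_\xi|^2=1$ gives
\begin{equation}\label{orth}
\langle\nabla b_\xi,\nabla u_w\rangle=0 .
\end{equation}
The forms $db_\xi$ and $du_w$ do not depend on $o$ and are
$\Gamma$-equivariant.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Visibility measures}\label{s4}

The map $\Phi$ is an analytic homeomorphism, but so far it might have critical
points. Fix a smooth volume $d\xi$ on $\partial X$ and write
$\Phi^*\mu_L=\rho(x,\xi)\,dx\,d\xi$. Thus $\rho(x,\cdot)\,d\xi$ is the
visibility measure of $x$, and its total mass does not depend on $x$. If
$\xi_1,\dots,\xi_{n-1}$ are analytic coordinates and
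$u_j=\partial b/\partial\xi_j$, then up to a smooth positive function of $\xi$
\begin{equation}\label{rho}
\rho\,dx=|db\wedge du_1\wedge\dots\wedge du_{n-1}| .
\end{equation}
The Jacobian of a smooth homeomorphism does not change sign. So $\rho\ge0$ is
locally an analytic function times a smooth positive function of $\xi$. By
proposition~\ref{boundary} it does not vanish identically on any leaf.

In rank one the following formula for the visibility measures is proved in
\cite{KP2}.

\begin{prop}\label{RN}
The function $f=e^{hb}\rho$ is positive and does not depend on $x$.
\end{prop}

\begin{proof}
We work on the compact manifold $N=(X\times\partial X)/\Gamma$, with the smooth
flow generated by $\nabla b$. Let $\hat f$ be the density of $\Phi^*\mu_L$ with
respect to a smooth volume on $N$. Locally $\hat f$ is a smooth positive
multiple of $f$. By \eqref{orth} and \eqref{rho} the flow preserves $\rho\,dx$.
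It also preserves $e^{-hb}dx$. Hence $f$ is constant along the flow, and
$N'=\{\hat f>0\}$ is invariant.

An element of $\Gamma$ multiplies $f$ by a positive function of $\xi$.
Therefore
$$
\vartheta=\nabla\log f\qquad\text{and}\qquad q=\frac{\Delta f}f
$$
are well defined on $N'$, and $\langle\vartheta,\nabla b\rangle=0$. A smooth
nonnegative function satisfies $|\nabla f|^2\le Cf$ locally, so
\begin{equation}\label{bound}
|\vartheta|^2+|q|\le C/\hat f .
\end{equation}
It suffices to prove that $\vartheta=0$ on $N'$.

\smallskip
\emph{Step 1: $q$ is a derivative along the flow.}
Where $f>0$, the functions $(b,u_1,\dots,u_{n-1})$ are local coordinates on the
leaf, and $\partial_b=\nabla b$. Let $\ell_j=\partial\log f/\partial\xi_j$,
the derivative being taken at fixed $x$. The function
$\kappa=\sum_j\partial_{u_j}\ell_j$ does not depend on the coordinates $\xi_j$,
and it is unchanged when $f$ is multiplied by a positive function of $\xi$. So
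it is a smooth function on $N'$. By \eqref{rho} the vector field
$$
Y=\sum_j\big((\partial_b\ell_j)\,\partial_{u_j}
-(\partial_{u_j}\ell_j)\,\partial_b\big)
$$
is divergence free for $\rho\,dx$. Differentiating
$\langle\nabla b,\nabla\log f\rangle=0$ with respect to $\xi_j$ gives
$\partial_b\ell_j=-du_j(\vartheta)$. Hence $Y=-\vartheta-\kappa\,\partial_b$.
The divergence of $\vartheta$ for $\rho\,dx$ is $q$. Therefore
\begin{equation}\label{cobound}
q=-\partial_b\kappa .
\end{equation}

\smallskip
\emph{Step 2: an auxiliary invariant measure.}
By lemma~\ref{negpower} and compactness there is $\delta\in(0,1)$ such that,
for each ball $B\subset X$, the integrals $\int_B\rho^{-\delta}dx$ are bounded
uniformly in $\xi$. Put $\alpha=1-\delta/2$. In the spirit of Patterson's
construction \cite{Pa}, define for $s\in(h,h+1)$
$$
R_s(x,\xi)=\int_Xe^{-s\,d(x,y)}\rho(y,\xi)\,dy .
$$
Since the volume entropy is $h$, we have $\int R_s(x,\xi)\,d\xi<\infty$. So for
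almost every $\xi$ the function $\log R_s(\cdot,\xi)$ is finite and
$s$-Lipschitz. The measure $\rho^\alpha R_s^{1-\alpha}dx\,d\xi$ is
$\Gamma$-invariant, and it is locally finite by H\"older's inequality. Let
$\mu_s$ be the probability measure on $N$ proportional to it.

On a ball $B$ the oscillation of $\log R_s(\cdot,\xi)$ is uniformly bounded.
Moreover $\int_B\rho^\alpha dx$ is a positive continuous function of $\xi$.
Since $\alpha-1-\delta/2=-\delta$, integration along the leaves gives
\begin{equation}\label{ui}
\int\hat f^{-1-\delta/2}\,d\mu_s\le C
\end{equation}
with $C$ independent of $s$.

Put $E_s=\nabla\log R_s+h\nabla b$. The function $\rho^\alpha$ is locally
Lipschitz since $\alpha\ge\frac12$. For a smooth vector field $Z$ on $N$
tangent to the leaves, integration by parts gives
$$
\int\big(\dv Z+\langle Z,\alpha\vartheta-h\nabla b+(1-\alpha)E_s\rangle\big)
\,d\mu_s=0 .
$$
The choice $Z=\nabla b$ yields $\int\langle\nabla b,E_s\rangle\,d\mu_s=0$.
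Together with $|E_s-h\nabla b|\le s$ this gives
$\int|E_s|^2d\mu_s\le s^2-h^2$.

Let $\mu$ be a weak limit of the $\mu_s$ along a sequence $s\to h$. By
\eqref{ui} we have $\mu(N')=1$ and $1/\hat f\in L^1(\mu)$, and we may pass to
the limit in integrals of continuous functions on $N'$ that are $O(1/\hat f)$.
Thus
\begin{equation}\label{ibp}
\int\big(\dv Z+\langle Z,\alpha\vartheta-h\nabla b\rangle\big)\,d\mu=0 .
\end{equation}
Taking $Z=\varphi\nabla b$ with $\varphi\in C^\infty(N)$ shows that $\mu$ is
flow invariant.

\smallskip
\emph{Step 3: conclusion.}
By \eqref{bound}, $q$ is $\mu$-integrable. By \eqref{cobound} and Poincar\'e
recurrence its time averages vanish almost everywhere. Hence
$\int q\,d\mu=0$.

Now apply \eqref{ibp} to the smooth field
$Z=\frac{\hat f}{\hat f+\eps}\vartheta$. Its divergence is
$$
\frac{\hat f}{\hat f+\eps}\big(q-|\vartheta|^2\big)
+\frac{\eps}{(\hat f+\eps)^2}\langle\nabla\hat f,\vartheta\rangle .
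$$
Since $\langle\nabla\hat f,\vartheta\rangle$ is bounded, both terms are
$O(1/\hat f)$ uniformly in $\eps$. Letting $\eps\to0$ we obtain
$$
(1-\alpha)\int|\vartheta|^2d\mu=\int q\,d\mu=0 .
$$
So $\vartheta=0$ $\mu$-almost everywhere. Equation \eqref{ibp} now says that
the lift of $\mu$ to $X\times\partial X$ has the form
$e^{-hb}dx\,d\nu(\xi)$. Its support is therefore a union of leaves, and by
proposition~\ref{minimal} it is everything. Hence $\vartheta=0$ on $N'$.
\end{proof}

\begin{cor}\label{affine}
$\Phi$ is an analytic diffeomorphism, and $U$, $S$, $D$ are analytic. If
$w_1,\dots,w_{n-1}$ is a basis of $T_\xi\partial X$, then
$$
(b_\xi,u_{w_1},\dots,u_{w_{n-1}}):X\to\R^n
$$
is a local diffeomorphism which pulls back Lebesgue measure to a constant
multiple of $e^{-hb_\xi}dx$.\qed
\end{cor}

We call such functions, up to additive constants, \emph{affine coordinates} on
the leaf. On the horospheres they give the usual affine structure of the leaves
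of a Lagrangian foliation \cite{We}. They define a flat connection $\hat\nabla$
along the leaves, which is analytic on $SM$. The bundle $v^\perp=\ker db$ is
parallel, and $\phi^t$ is the translation in the coordinate $b$.

The divergence in affine coordinates is
$\Div Z=\dv Z-h\langle Z,\nabla b\rangle$. Let $Z$ be a vector field on $SM$
tangent to the leaves, such that $Z$ and its first derivatives along the leaves
are continuous. Then proposition~\ref{RN} and a partition of unity give
\begin{equation}\label{stokes}
\int_{SM}\Div Z\,d\mu_L=0 .
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The rank of an asymptotically harmonic manifold}\label{s5}

Following \cite{Kn} we put $\cL(v)=\ker D(v)$ and call $1+\dim\cL(v)$ the rank
of $v$. Let $k+1$ be the smallest rank that occurs, and let $m=n-1-k$. Let
$\cR$ be the open set of vectors of rank $k+1$. The maps $U_v(t)$ and $S_v(t)$
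agree on $\cL(v)$ and send it onto $\cL(\phi^tv)$. In particular $\cR$ is flow
invariant. On $\cR$ we put $\cD(v)=\R v\oplus\cL(v)$, and we write $\pdet D$
for the product of the $m$ positive eigenvalues of $D$.

\begin{dfn}
For a $k$-form $\omega$ on $v^\perp$ let $*\omega\in\Lambda^mv^\perp$ be its
Hodge dual, and put
$$
K_v(\omega)=\langle\Lambda^mD(v)\,{*\omega},{*\omega}\rangle .
$$
\end{dfn}

This quadratic form depends analytically on $v\in SM$ and vanishes exactly when
$v\notin\cR$. If $v\in\cR$ and $x_1,\dots,x_k$ is an orthonormal basis of
$\cL(v)$, then
\begin{equation}\label{Kform}
K_v(\omega)=\pdet D(v)\;\omega(x_1,\dots,x_k)^2 .
\end{equation}
For $k=0$ it is $\det D$, whose flow invariance is used in \cite{HKS,Kn,Zi}.

\begin{lemma}\label{invariance}
{\rm (a)} $K$ is flow invariant, that is,
$K_{\phi^tv}(\omega)=K_v(U_v(t)^*\omega)$.

{\rm (b)} If $J(t)=U_v(t)x$, then $\langle DJ,J\rangle'=|DJ|^2$.
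\end{lemma}

\begin{proof}
The Riccati equations give $D'=S^2-U^2=-UD-DS$. Let $v\in\cR$, and let $\Pi_0$
be the orthogonal projection onto $\cL$. We have $\tr(U+S)=0$, and $U=S$ on
$\cL$. Hence
$$
(\log\pdet D)'=-\tr\big((\id-\Pi_0)(U+S)\big)=2\tr(\Pi_0U).
$$
The right side is twice the logarithmic derivative of the Jacobian of
$U_v(t)|_{\cL(v)}$. So (a) follows from \eqref{Kform}. Since $J'=UJ$,
$$
\langle DJ,J\rangle'=|SJ|^2-|UJ|^2+2\langle UJ-SJ,UJ\rangle=|DJ|^2 .
\qedhere
$$
\end{proof}

From now on we write affine coordinates as $(b,p,y)$ with $p\in\R^k$ and
$y\in\R^m$, and we put $\omega=dp_1\wedge\dots\wedge dp_k$. Then $K(\omega)$ is
an analytic function on the leaf which is constant along the flow. The next
lemma is an analogue of the classical description of Gauss maps of constant
rank, see \cite{HN}.

\begin{lemma}\label{poly}
Let $\nabla b_\xi(x_0)\in\cR$. Choose affine coordinates with $p(x_0)=0$ and
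$y(x_0)=0$ such that $\omega|_\cL\ne0$ at $x_0$. Near $x_0$ the distribution
$\cD$ is integrable, and its integral manifolds have the form
$$
\Sigma_z=\{y=z+A(z)p\},\qquad z\in\R^m\text{ small},
$$
with linear maps $A(z)$. Let $Q_z(p)=\det\partial_z(z+A(z)p)$, a polynomial in
$p$ of degree at most $m$. Then $K(\omega)\,Q_z(p)$ is constant on each
$\Sigma_z$.
\end{lemma}

\begin{proof}
Define $\eta=\eta(x,\xi)\in\partial X$ by
$\nabla b_\xi(x)+\nabla b_\eta(x)=0$. This is an analytic map. The differential
of $(x,\xi)\mapsto(\xi,\eta)$ sends $(\dot x,w)$ to the pair $(w,w')$
determined by
\begin{equation}\label{gauss}
D\dot x+\nabla u_w+\nabla u_{w'}=0,
\end{equation}
where $D$ is extended by $D\,\nabla b_\xi=0$. On $\cR$ its kernel is $\cD$, and
its image is
$$
T=\{(w,w')\in T_\xi\partial X\times T_\eta\partial X\mid
d(u_w+u_{w'})=0\text{ on }\cD\}.
$$
By the constant rank theorem $\cD$ is integrable, and both $\eta$ and $T$ are
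constant along each local integral manifold $\Sigma$. Fix such a $\Sigma$. If
$d(u_w+u_{w'})$ vanishes on $\cD$ at one point of $\Sigma$, it follows that
$u_w+u_{w'}$ is constant on $\Sigma$.

Taking $w'=0$, we find $m$ independent functions $u_w$ that are constant on
$\Sigma$. So $\Sigma$ is affine and has the form $\Sigma_z$. Taking $w=0$, we
find $m$ independent functions $y'_a=u_{w'_a}$ that are constant on $\Sigma$.
Here $w'_1,\dots,w'_m$ is a basis of the image of $d_x\eta$. Finally, there are
functions $p_i'$ of the form $u_{w'}$ such that $p_i-p_i'$ is constant on
$\Sigma$.

Along $\Sigma$ the forms $dp_i-dp_i'$ lie in the span of the $dy_a'$. So the
$(n-1)$-forms $dp\wedge dy'$ and $dp'\wedge dy'$ agree there, and they are
nonzero. By corollary~\ref{affine}, the norms of $dp'\wedge dy'$ and
$dp\wedge dy$ are constant multiples of $e^{-hb_\eta}$ and $e^{-hb_\xi}$
respectively. Also $b_\xi+b_\eta$ is constant on $\Sigma$. Hence
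$$
\det\Big(\frac{\partial y_a'}{\partial y_c}\Big)
=\text{const}\cdot e^{2hb_\xi}\qquad\text{on }\Sigma .
$$
Near $\Sigma$ the point $\eta$ is a function of $z$ alone. So along $\Sigma$ we
have $\partial\eta/\partial y_a=\sum_cB_{ca}w_c'$ with
$\det B=\text{const}/Q_z(p)$. By \eqref{gauss},
$D\partial_{y_a}=-\sum_cB_{ca}\nabla y_c'$. Therefore
$$
\det\langle D\partial_{y_a},\partial_{y_c}\rangle
=\text{const}\cdot\frac{e^{2hb_\xi}}{Q_z(p)}\qquad\text{on }\Sigma .
$$
Corollary~\ref{affine} also gives
\begin{equation}\label{star}
*\omega=\text{const}\cdot e^{-hb_\xi}\,
\partial_{y_1}\wedge\dots\wedge\partial_{y_m},
\end{equation}
and the lemma follows.
\end{proof}

\begin{lemma}\label{onlyp}
Let $v=\nabla b_\xi(x_0)$, and let $F\subset v^\perp$ be a subspace of
dimension $m$. Suppose that, as $t\to\infty$, the norm of $U_v(-t)|_F$ decays
exponentially and its Jacobian is $e^{-ht+o(t)}$. Choose affine coordinates
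such that the $\partial_{y_a}$ span $F$ at $x_0$. Then near $x_0$ the function
$K(\omega)$ depends only on $p$.
\end{lemma}

\begin{proof}
Consider a partial derivative of $K(\omega)$ of order $j$ in the variables
$(p,y)$ which involves at least one $y_a$. By flow invariance it has the same
value at $x_0$ and at $c_v(-t)$. The tensor $\hat\nabla^jK$ is bounded, since
$SM$ is compact. So this value is bounded by a constant times $|\omega|^2$
times the product of the lengths of the $j$ coordinate vectors, all taken at
$c_v(-t)$.

By \eqref{star}, $|\omega|=e^{o(t)}$ there. The $\partial_{p_i}$ grow at most
subexponentially by lemma~\ref{subexp}, and the $\partial_{y_a}$ decay
exponentially. So the derivative vanishes at $x_0$. The claim follows since
$K(\omega)$ is analytic.
\end{proof}

\begin{theorem}\label{constrank}
All vectors in $SM$ have the same rank.
\end{theorem}

\begin{proof}
The smallest positive eigenvalue of $D$ has positive time average along almost
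every orbit in $\cR$. By lemma~\ref{invariance}(b), $U_v(t)x$ then grows
exponentially for all $x\notin\cL(v)$. On $\cL(v)$ the exponents vanish by
lemma~\ref{subexp}. So for almost every $v\in\cR$ the sum $F$ of the Oseledets
spaces of $U_v(t)$ with positive exponents is a complement of $\cL(v)$. These
exponents add up to $h$, so $F$ satisfies the hypotheses of lemma~\ref{onlyp}.

Fix one such $v=\nabla b_{\xi_0}(x_0)$. By lemmas~\ref{poly} and~\ref{onlyp},
$K(\omega)\,Q_0(p)$ is a nonzero constant near $x_0$. Both factors are analytic
functions on $X$, so
\begin{equation}\label{KQ}
K(\omega)\,Q_0(p)=\text{const}\ne0\qquad\text{on the whole leaf of }\xi_0 .
\end{equation}

We carry this over to all leaves. For $\xi\in\partial X$ let $\mathcal V_\xi$
be the span of the functions $K(\omega')$ on $X$, where $\omega'$ runs through
the $k$-forms with constant coefficients in the $du_w$,
$w\in T_\xi\partial X$. Let $\mathcal P_\xi$ be the space of polynomials of
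degree at most $m$ in these $u_w$. Both are $\Gamma$-equivariant families of
spaces of analytic functions on $X$. Locally in $\xi$, each is spanned by
finitely many functions that depend continuously on $\xi$. Their dimensions are
thus lower semicontinuous and $\Gamma$-invariant, hence constant by
proposition~\ref{minimal}. So $\mathcal V$ and $\mathcal P$ are continuous
vector bundles over $\partial X$.

Consider the set of those $\xi$ for which there are nonzero elements
$\varphi\in\mathcal V_\xi$ and $Q\in\mathcal P_\xi$ such that $\varphi Q$ is
constant on $X$. It is closed, by compactness of the sphere bundles of
$\mathcal V$ and $\mathcal P$. It is $\Gamma$-invariant, and it is nonempty by
\eqref{KQ}. So it is all of $\partial X$. A product of two nonzero analytic
functions is not identically zero, so the constant is not zero. Hence $\varphi$
has no zeros. It follows that $K_v\ne0$ for all $v$, that is, $\cR=SM$.
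\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Exclusion of higher rank}\label{s6}

As in \cite[section 6]{Kn}, constant rank leads to partial hyperbolicity. We
only need the part of the splitting that is tangent to the leaves.

\begin{lemma}\label{splitting}
There is a continuous flow invariant splitting $v^\perp=\cL(v)\oplus F(v)$ over
$SM$ such that each $F(v)$ satisfies the hypotheses of lemma~\ref{onlyp}. The
bundle $F$ is $\hat\nabla$-parallel along the leaves.
\end{lemma}

\begin{proof}
By theorem~\ref{constrank} the positive eigenvalues of $D$ have a lower bound
$2\lambda>0$. By lemma~\ref{invariance}(b), for $t\ge0$ the map induced by
$U_v(-t)$ on $v^\perp/\cL$ has norm at most $Ce^{-\lambda t}$. By
lemma~\ref{subexp}, the maps $U_v(-t)$ and $U_v(t)|_\cL$ have norm at most
$C_\eps e^{\eps t}$. Take $\eps<\lambda/2$.

Let $\Pi_0$ be the orthogonal projection onto $\cL$, and let
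$$
\Pi_t(v)=U_v(-t)^{-1}\,\Pi_0(\phi^{-t}v)\,U_v(-t)
$$
be its image under the flow. For $0\le s\le1$ the bounded tensor $\Pi_s-\Pi_0$
vanishes on $\cL$ and has values in $\cL$. Hence
$\|\Pi_{t+s}-\Pi_t\|\le Ce^{(\eps-\lambda)t}$. So $\Pi_t$ converges uniformly
to a flow invariant projection onto $\cL$. Let $F$ be its kernel. Since
$F\cong v^\perp/\cL$, the norm of $U_v(-t)|_F$ decays exponentially. Its
Jacobian is $e^{-ht+o(t)}$, because the Jacobian on $\cL$ is $e^{o(t)}$.

The smooth bundle $F_t=\ker\Pi_t$ has the second fundamental form
$H_t(x,x')=\Pi_t\hat\nabla_xx'$, where $x\in v^\perp$ and $x'$ is a section of
$F_t$. The flow preserves $\hat\nabla$, so $H_t$ is the image of $H_0$ under
the flow. For $x'\in F_t$ the vector $U_v(-t)x'$ is orthogonal to $\cL$, so its
length is at most $Ce^{-\lambda t}|x'|$. Hence
$\|H_t\|\le Ce^{(2\eps-\lambda)t}$. In affine coordinates on a horosphere,
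$F_t$ is thus a map into a Grassmannian whose derivative tends to zero locally
uniformly. So $F$ is parallel along the horospheres. It is parallel along the
flow by invariance.
\end{proof}

\begin{theorem}\label{rankone}
All vectors in $SM$ have rank one.
\end{theorem}

\begin{proof}
Suppose that $k\ge1$.

\smallskip
\emph{Step 1: a linear form on $\cD$.}
By lemma~\ref{poly}, $\cD$ is tangent to a foliation of each leaf. We give its
integral manifolds the volume $\Omega=(\pdet D)^{-1/2}\vol_\cD$. For a section
$Z$ of $\cD$ put
$$
\beta(Z)=\Div Z-\dv_\Omega Z,
$$
where $\dv_\Omega$ is the divergence within the integral manifolds. This
expression is tensorial in $Z$. So $\beta$ is a smooth section of $\cD^*$ over
$SM$.

Fix $\xi$. Since $F$ is parallel, the space
$$
C_\xi=\{w\in T_\xi\partial X\mid du_w=0\text{ on }F\}
$$
does not depend on the point of $X$ at which the condition is imposed. It has
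dimension $k$, and it depends continuously and equivariantly on $\xi$. Choose a
basis $w_1,\dots,w_k$ of $C_\xi$, and put $p_0=b_\xi$ and $p_i=u_{w_i}$. Then
$F$ is the common kernel of $dp_0,\dots,dp_k$. Let $e_0,\dots,e_k$ be the frame
of $\cD$ dual to these forms. Thus $e_0=\nabla b_\xi$.

Put $\psi=\frac12\log K(\omega)$, where $\omega=dp_1\wedge\dots\wedge dp_k$. By
lemma~\ref{onlyp}, $\psi$ is locally a function of $p_1,\dots,p_k$. By
\eqref{Kform},
$$
\Omega=e^{-\psi}\,|dp_0\wedge\dots\wedge dp_k|\qquad\text{on }\cD .
$$
In the coordinates $(b,p,z)$ of lemma~\ref{poly}, the $e_a$ are coordinate
fields and the affine volume has density $Q_z(p)$. That lemma therefore gives
\begin{equation}\label{dive}
\Div e_a=-2\,e_a\psi\qquad\text{and}\qquad\beta(e_a)=-e_a\psi
\qquad(0\le a\le k).
\end{equation}
In particular $\beta(\nabla b)=0$ on every leaf.

\smallskip
\emph{Step 2: variation of the leaf.}
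Let $\xi(\tau)$ be a curve with $\xi(0)=\xi$ and $\dot\xi(0)=w\in C_\xi$. Let
$\cD^\tau$, $\Omega^\tau$ and $\beta^\tau$ be the objects on $X$ that belong to
the leaf of $\xi(\tau)$. We keep the functions $p_a$ and the operator $\Div$ of
the leaf of $\xi$ fixed. On a bounded part of $X$ and for small $\tau$, let
$e_a^\tau$ be the frame of $\cD^\tau$ dual to $dp_0,\dots,dp_k$. Define
$\psi^\tau$ by
$\Omega^\tau=e^{-\psi^\tau}|dp_0\wedge\dots\wedge dp_k|$ on $\cD^\tau$. The
$p_a$ are coordinates on the integral manifolds of $\cD^\tau$, with coordinate
fields $e_a^\tau$. Hence
$$
\beta^\tau(e_a^\tau)=\Div e_a^\tau-h\,e_a^\tau(b_{\xi(\tau)}-b_\xi)
+e_a^\tau\psi^\tau .
$$
Let $Z_a(w)$, $\sigma(w)$ and $\dot\beta_a(w)$ be the derivatives at $\tau=0$
of $e_a^\tau$, $\psi^\tau$ and $\beta^\tau(e_a^\tau)$. They are defined on all
of $X$ and are linear in $w$. Each $dp_c$ vanishes on $Z_a(w)$. So $Z_a(w)$ is
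tangent to $F$, and $Z_a(w)\psi=0$. Differentiating, we obtain
\begin{equation}\label{variation}
\dot\beta_a(w)=\Div Z_a(w)-h\,e_a(u_w)+e_a\sigma(w).
\end{equation}

Consider the vector fields
\begin{align*}
Y_1&=\sum_{i=1}^k(e_i\psi)\big(Z_0(w_i)+\sigma(w_i)\,e_0\big),\\
Y_2&=\sum_{i=1}^k\big(Z_i(w_i)+\sigma(w_i)\,e_i\big).
\end{align*}
Under a change of the basis $w_i$, the $e_i$ and the $Z_i$ transform dually.
The function $\psi^\tau$ changes by a constant independent of $\tau$, and $Z_0$
does not change. So $Y_1$ and $Y_2$ do not depend on the basis, and they
descend to $SM$. They are smooth expressions in $x$, $\xi$ and
$w_1,\dots,w_k$, and locally the basis can be chosen continuously in $\xi$.
Hence \eqref{stokes} applies to both.

\smallskip
\emph{Step 3: $\beta$ vanishes.}
We have $\nabla b_{\xi(\tau)}=\sum_adp_a(\nabla b_{\xi(\tau)})\,e_a^\tau$.
Differentiate the identity $\beta^\tau(\nabla b_{\xi(\tau)})=0$. Using
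\eqref{dive} and $d\psi=\sum_a(e_a\psi)\,dp_a$, we get
$$
\dot\beta_0(w)=-\sum_adp_a(\nabla u_w)\,\beta(e_a)
=\langle\nabla\psi,\nabla u_w\rangle .
$$
Since $e_0u_w=0$ and $\Div e_0=0$, equation \eqref{variation} with $a=0$ and
$w=w_i$ becomes
$$
\langle\nabla\psi,\nabla p_i\rangle=\Div\big(Z_0(w_i)+\sigma(w_i)\,e_0\big).
$$
The function $e_i\psi=\partial\psi/\partial p_i$ is constant along $F$ and
along $e_0$. Multiplying by it and summing over $i$ gives
$$
|\nabla\psi|^2=\Div Y_1 .
$$
By \eqref{stokes} and continuity, $\nabla\psi=0$ on every leaf. By
\eqref{dive}, $\beta=0$ on all of $SM$ and $\Div e_a=0$.

\smallskip
\emph{Step 4: the contradiction.}
The left side of \eqref{variation} now vanishes. Take $a=i$ and $w=w_i$, and
sum over $i$. Since $e_i(u_{w_i})=1$ and $\Div e_i=0$, we obtain
$$
hk=\Div Y_2 .
$$
By \eqref{stokes}, $hk=0$. This contradicts $h>0$ and $k\ge1$.
\end{proof}

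We can now apply the following consequence of \cite{FL,BFL,BCG}.

\begin{theorem}[{\cite[Theorem 3.6]{Kn}}]\label{rigidity}
If a compact Riemannian manifold has Anosov geodesic flow and its horospheres
have constant mean curvature, then it is locally symmetric of negative
curvature.
\end{theorem}

\begin{theorem}\label{main}
Let $M$ be a closed connected asymptotically harmonic manifold whose
horospheres have mean curvature $h>0$. Then $M$ is a locally symmetric space of
negative sectional curvature.
\end{theorem}

\begin{proof}
By theorem~\ref{rankone}, $G(v)+G(-v)\ge D(v)>0$ for all $v$. So the stable and
unstable Green bundles are everywhere transverse. By a theorem of P.~Eberlein
\cite{Eb}, a compact manifold without conjugate points with this property has
Anosov geodesic flow. Now apply theorem~\ref{rigidity}.
\end{proof}

\begin{cor}
Let $M$ be a closed connected asymptotically harmonic manifold whose
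fundamental group is not of intermediate growth. Then $M$ is flat or locally
symmetric of negative curvature.
\end{cor}

\begin{proof}
If $\pi_1(M)$ has exponential growth, then $h>0$ by lemma~\ref{mean}, and
theorem~\ref{main} applies. A closed manifold without conjugate points whose
fundamental group has polynomial growth is flat \cite{Leb}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Appendix}

We prove the two facts on analytic functions used above. The first is a variant
of Bernstein's theorem on separate analyticity.

\begin{lemma}\label{propagate}
Let $X$ be a connected analytic Riemannian manifold and $O\subset\R^l$ an open
set. Let $f:X\times O\to\R$ be continuous, and harmonic in the first variable.
If $f$ is analytic on $B\times O$ for some ball $B$, then $f$ is analytic on
$X\times O$.
\end{lemma}

\begin{proof}
We may assume $[-1,1]^l\subset O$ and prove analyticity on $X\times(-1,1)^l$.
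Let $c_\nu(x)$, $\nu\in\mathbb Z^l$, be the Fourier coefficients of
$\theta\mapsto f(x,\cos\theta_1,\dots,\cos\theta_l)$. They are harmonic and
locally bounded, uniformly in $\nu$. After shrinking $B$, the hypothesis gives
$|c_\nu|\le Ce^{-\eps|\nu|}$ on $B$.

Let $X_0\supset B$ be open, connected and relatively compact. By the interior
estimates for analytic elliptic equations, the $c_\nu$ extend to uniformly
bounded holomorphic functions on a fixed connected complex neighborhood
$\mathcal U$ of $X_0$. By the two constants theorem, for each compact set
$E\subset\mathcal U$ there is $a\in(0,1)$ such that
$$
\sup_E|c|\le\big(\sup_B|c|\big)^a\big(\sup_{\mathcal U}|c|\big)^{1-a}
$$
for all bounded holomorphic functions $c$ on $\mathcal U$. So the $c_\nu$ decay
exponentially on $E$. Hence the Fourier series converges to a holomorphic
function near $X_0\times\R^l$. Since $\cos:(0,\pi)\to(-1,1)$ is an analytic
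diffeomorphism, the claim follows.
\end{proof}

\begin{lemma}\label{negpower}
Let $\rho(x,\tau)$ be analytic near $(0,0)\in\R^n\times\R^l$, with
$\rho(\cdot,0)\not\equiv0$. Then there are $\delta>0$ and a ball $B$ about $0$
such that $\int_B|\rho(x,\tau)|^{-\delta}dx$ is bounded for small $\tau$.
\end{lemma}

\begin{proof}
We may assume $\rho(0,0)=0$. After a linear change of $x$, the Weierstrass
preparation theorem writes $\rho$ as a nonvanishing function times a monic
polynomial in $x_1$ of some degree $j$. Let $\delta<1/j$. By H\"older's
inequality, the integral of $\prod_{i=1}^j|x_1-a_i|^{-\delta}$ over a fixed
bounded interval has a bound independent of the roots $a_i\in\mathbb C$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{thebibliography}{KPP}

\bibitem[BCG]{BCG}
G.~Besson, G.~Courtois, S.~Gallot.
\textit{Entropies et rigidit\'es des espaces localement sym\'etriques de
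courbure strictement n\'egative},
Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem[BFL]{BFL}
Y.~Benoist, P.~Foulon, F.~Labourie.
\textit{Flots d'Anosov \`a distributions stable et instable
diff\'erentiables},
J. Amer. Math. Soc. \textbf{5} (1992), 33--74.

\bibitem[DK]{DK}
D.~DeTurck, J.~Kazdan.
\textit{Some regularity theorems in Riemannian geometry},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{14} (1981), 249--260.

\bibitem[Eb]{Eb}
P.~Eberlein.
\textit{When is a geodesic flow of Anosov type? I},
J. Differential Geom. \textbf{8} (1973), 437--463.

\bibitem[FL]{FL}
P.~Foulon, F.~Labourie.
\textit{Sur les vari\'et\'es compactes asymptotiquement harmoniques},
Invent. Math. \textbf{109} (1992), 97--111.

\bibitem[He]{He}
J.~Heber.
\textit{On harmonic and asymptotically harmonic homogeneous spaces},
Geom. Funct. Anal. \textbf{16} (2006), 869--890.

\bibitem[HKS]{HKS}
J.~Heber, G.~Knieper, H.~Shah.
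\textit{Asymptotically harmonic spaces in dimension 3},
Proc. Amer. Math. Soc. \textbf{135} (2007), 845--849.

\bibitem[HN]{HN}
P.~Hartman, L.~Nirenberg.
\textit{On spherical image maps whose Jacobians do not change sign},
Amer. J. Math. \textbf{81} (1959), 901--920.

\bibitem[Kn]{Kn}
G.~Knieper.
\textit{New results on noncompact harmonic manifolds},
Comment. Math. Helv. \textbf{87} (2012), 669--703; arXiv:0910.3872.

\bibitem[KP1]{KP1}
G.~Knieper, N.~Peyerimhoff.
\textit{Geometric properties of rank one asymptotically harmonic manifolds},
J. Differential Geom. \textbf{100} (2015), 507--532.

\bibitem[KP2]{KP2}
G.~Knieper, N.~Peyerimhoff.
\textit{Harmonic functions on rank one asymptotically harmonic manifolds},
J. Geom. Anal. \textbf{26} (2016), 750--781.

\bibitem[KPP]{KPP}
G.~Knieper, J.H.~Park, N.~Peyerimhoff.
\textit{Horospherical mean curvature functions and D'Atri spaces},
arXiv:2510.04572.

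\bibitem[Leb]{Leb}
N.~Lebedeva.
\textit{On spaces of polynomial growth with no conjugate points},
St. Petersburg Math. J. \textbf{16} (2005), 341--348.

\bibitem[Led]{Led}
F.~Ledrappier.
\textit{Harmonic measures and Bowen--Margulis measures},
Israel J. Math. \textbf{71} (1990), 275--287.

\bibitem[Mo]{Mo}
C.B.~Morrey.
\textit{On the analyticity of the solutions of analytic non-linear elliptic
systems of partial differential equations I},
Amer. J. Math. \textbf{80} (1958), 198--218.

\bibitem[Pa]{Pa}
S.J.~Patterson.
\textit{The limit set of a Fuchsian group},
Acta Math. \textbf{136} (1976), 241--273.

\bibitem[RSh]{RSh}
A.~Ranjan, H.~Shah.
\textit{Busemann functions in a harmonic manifold},
Geom. Dedicata \textbf{101} (2003), 167--183.

\bibitem[Ru]{Ru}
D.~Ruelle.
\textit{Ergodic theory of differentiable dynamical systems},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{50} (1979), 27--58.

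\bibitem[Sc]{Sc}
S.J.~Schreiber.
\textit{On growth rates of subadditive functions for semiflows},
J. Differential Equations \textbf{148} (1998), 334--350.

\bibitem[Sh]{Sh}
H.~Shah.
\textit{Geometry of asymptotically harmonic manifolds with minimal
horospheres},
arXiv:1703.00341.

\bibitem[SS]{SS}
V.~Schroeder, H.~Shah.
\textit{On 3-dimensional asymptotically harmonic manifolds},
Arch. Math. (Basel) \textbf{90} (2008), 275--278.

\bibitem[We]{We}
A.~Weinstein.
\textit{Symplectic manifolds and their Lagrangian submanifolds},
Adv. Math. \textbf{6} (1971), 329--346.

\bibitem[Zi]{Zi}
A.M.~Zimmer.
\textit{Compact asymptotically harmonic manifolds},
J. Mod. Dyn. \textbf{6} (2012), 377--403; arXiv:1205.2271.

\end{thebibliography}
\end{document}
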